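\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]

\renewcommand{\r}{\rho}
\renewcommand{\u}{{\bf u}}
\renewcommand{\H}{{\bf H}}
\newcommand{\w}{{\bf w}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bM}{{\mathbb M}}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\bI}{{\mathbb I}}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\na}{\nabla}
\newcommand{\dl}{\delta}
\newcommand{\e}{\varepsilon}
\renewcommand{\O}{\Omega}
\newcommand{\ov}{\overline}

\title[Weak Solutions for a Perfect Gas]
{Global Weak Solutions for Two-Dimensional Magnetohydrodynamic Flows of a Heat-Conducting Perfect Gas}
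\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Global weak solutions of the full compressible Navier-Stokes and magnetohydrodynamic equations are constructed in a bounded planar domain, for arbitrary data of finite energy and entropy, when the gas obeys Boyle's law $p=\rho\theta$ at all densities. No cold pressure is added. In the presence of black-body radiation, the solutions are weak solutions in the usual sense, and all transport coefficients may be constant. Without radiation, the same holds for a class of superlinear heat conductivities, except that Fourier's law and the formula for the entropy production are imposed only outside the vacuum.
\end{abstract}

\maketitle

\section{Introduction}

The equations of state used in the mathematical theory of compressible flows are largely dictated by what can be proved. The low Mach number limit of Hu and Wang \cite{HW1}, for example, is carried out for the isentropic pressure $\r^\gamma$ with $\gamma$ larger than half the dimension, a range in which global weak solutions were available \cite{HW3}. A real gas or plasma, however, conducts heat, and its pressure is ordinarily given by Boyle's law. For this law the first ingredient of such a theory, the existence of global weak solutions with large data, has been a long-standing open problem in every dimension larger than one; see \cite{L,F}. The equations of a planar heat-conducting magnetohydrodynamic (MHD) flow are
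\begin{equation}\label{mhd}
\begin{cases}
\r_t+\Dv(\r\u)=0,\\
(\r\u)_t+\Dv(\r\u\otimes\u)+\na p=\Dv(\bS+\bM),\\
(\r s)_t+\Dv(\r s\u)-\Delta K(\theta)=\sigma,\\
\H_t-\na\times(\u\times\H)=-\na\times(\nu\na\times\H),\quad \Dv\H=0.
\end{cases}
\end{equation}
Here $\r$ is the density, $\theta$ the temperature, $\u\in\R^2$ the velocity and $\H\in\R^2$ the magnetic field. The quantities $\na\times\H$ and $\u\times\H$ are scalars, and $\na\times j=(\partial_2j,-\partial_1j)$ for a scalar $j$. The viscous stress, the Maxwell stress, the potential of the entropy flux and the entropy production are
\begin{gather*}
\bS=\mu(\na\u+\na\u^\top)+\lambda\Dv\u\,\bI,\qquad
\bM=\H\otimes\H-\tfrac12|\H|^2\bI,\\
K(\theta)=\int_1^\theta\frac{\kappa(z)}z\,dz,\qquad
\sigma=\frac{\bS:\na\u+\nu|\na\times\H|^2}{\theta}+\kappa(\theta)|\na\log\theta|^2 .
\end{gather*}
The constants $\mu$, $\mu+\lambda$ and $\nu$ are positive, and the heat conductivity $\kappa\in C^1[0,\infty)$ satisfies
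\begin{equation}\label{kappa}
c(1+\theta^\alpha)\le\kappa(\theta)\le C(1+\theta^\alpha),\qquad c>0 .
\end{equation}
The pressure, internal energy and entropy are those of a monatomic perfect gas, together with black-body radiation with constant $a\ge0$:
\begin{equation}\label{eos}
p=\r\theta+\frac a3\theta^4,\qquad \r e=\frac32\r\theta+a\theta^4,\qquad
\r s=\r\log\frac{\theta^{3/2}}\r+\frac{4a}3\theta^3 .
\end{equation}
For $\H=0$, \eqref{mhd} is the Navier-Stokes-Fourier system. The purpose of this paper is to construct global weak solutions of \eqref{mhd}--\eqref{eos} with no restriction on the size of the data.

For the perfect gas, global solutions are known in one dimension \cite{KS}, under symmetry \cite{HJ}, and for data of small energy \cite{Hoff,HL}. The general theory of weak solutions has required a \emph{cold pressure}, that is, a part of $p$ which survives at zero temperature. It grows like a superlinear power of $\r$ in the work of Feireisl \cite{F} and Feireisl-Novotn\'y \cite{FN,FN2}, and in the MHD theories of Ducomet-Feireisl \cite{DF} and Hu-Wang \cite{HW2}. Bresch and Desjardins \cite{BD} use density-dependent viscosities and a cold pressure which is singular at the vacuum. The closest earlier theorem known to us is due to Pokorn\'y and Sk\v r\'\i\v sovsk\'y \cite{PS}, who treat in two dimensions the law $p\sim\r\theta+\r\log^\beta(1+\r)+\theta^4$ with $\beta$ sufficiently large. The planar isothermal system, in which $p=\r$ and there is no temperature, was solved by Plotnikov and Weigant \cite{PW}; see also \cite{Y}. Large strong solutions of a two-dimensional full system with vacuum at infinity are the subject of the recent preprint \cite{LS}. We are concerned with a bounded domain and with data that have only finite energy and entropy.

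Without a cold pressure, the energy and entropy bound $\r$ only in $L\log L$, and $\r\theta$ and $\r|\u|^2$ only in $L^1$. This causes three difficulties.

First, the pressure could concentrate. We exclude this by testing the equations with the gradient of a convex function of space and time. The use of a Brenier potential for this purpose is Serre's idea \cite{S}. His argument needs a positive stress tensor, and thus does not cover viscous flows. We replace the potential by an envelope, in the spirit of Lasry-Lions \cite{LL}, which is still convex but has a bounded spatial Hessian. Improved pressure estimates for viscous barotropic flows were recently found by Hong, Peng and Zhu \cite{HPZ}, who reach $\gamma>4/3$ on the three-dimensional torus; see also \cite{LZ}, and \cite{LS} for another use of convex potentials. We claim no priority for estimates of this type in the barotropic setting. The version proved here assumes no relation between $p$ and $\r$, and holds up to the boundary.

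Second, the pressure gives no control of the density where the gas is cold. As a result, we obtain equi-integrability of the kinetic energy but no bound in a better Lebesgue space, and the usual commutator proof of the effective viscous flux identity \cite{L,F} is not available. We give a proof without commutators. It combines the strong convergence of the velocity outside the vacuum with a Lipschitz truncation \cite{AF}, used as in \cite{CDM}.

Third, the oscillations of the density are controlled only in a weighted $L^2$ space, while the method of \cite{F} needs an exponent above two. We work instead with the variance of the Young measure, an idea which goes back to the kinetic method of Plotnikov and Soko\l owski \cite{PSo}. The weight in this variance is exactly dual to the weight in the entropy production.

Section 2 contains the definition of weak solutions and the main results. Section 3 is devoted to the pressure estimate. The case $a>0$ is treated in Section 4, and the case $a=0$ in Section 5.

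\bigskip

\section{Main Results}

Let $\O\subset\R^2$ be a smooth bounded domain with normal ${\bf n}$, let $T>0$, and put $Q_T=(0,T)\times\O$. The wall is rigid, thermally insulated and perfectly conducting:
\begin{equation}\label{bc}
\u=0,\quad \na\theta\cdot{\bf n}=0,\quad \H\cdot{\bf n}=0,\quad \na\times\H=0\qquad\text{on }\partial\O .
\end{equation}
The total energy is
$$E=\int_\O\Big(\frac12\r|\u|^2+\r e+\frac12|\H|^2\Big)dx .$$
The initial data $(\r_0,\u_0,\theta_0,\H_0)$ are measurable, with energy $E_0$ and entropy density $(\r s)_0$. We assume only that
\begin{equation}\label{data}
\begin{gathered}
\r_0\ge0,\quad \int_\O\r_0\,dx>0,\quad \theta_0>0,\quad E_0<\infty,\\
\r_0\log\r_0,\ \r_0\log\theta_0\in L^1(\O),\quad \Dv\H_0=0,\quad \H_0\cdot{\bf n}|_{\partial\O}=0 .
\end{gathered}
\end{equation}

Let $\mathcal B$ be the set of $b\in C^1[0,\infty)$ such that $b'$ has compact support. Double integrals are taken over $Q_T$ unless another set is indicated. Following \cite{FN,DF}, we call $(\r,\u,\theta,\H)$ a \emph{weak solution} if the following conditions hold, all the integrands being integrable.

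\begin{enumerate}
\item[(i)] We have $\r\ge0$, $\theta>0$, $\r\in C([0,T];L^1(\O))$ and $\log\theta\in L^2(0,T;H^1(\O))$. For some $r>1$, $\u\in L^r(0,T;W^{1,r}_0(\O))$ and $\H\in L^r(0,T;W^{1,r}(\O))$, with $\Dv\H=0$ and $\H\cdot{\bf n}|_{\partial\O}=0$.

\item[(ii)] For $b(z)=z$ and for all $b\in\mathcal B$, and for all $\phi\in C^1_c([0,T)\times\ov\O)$,
$$\iint \Big(b(\r)(\phi_t+\u\cdot\na\phi)+\big(b(\r)-\r b'(\r)\big)\Dv\u\,\phi\Big)+\int_\O b(\r_0)\phi(0)=0 .$$

\item[(iii)] For all vector fields $\varphi\in C^1_c([0,T)\times\O)$ and $\psi\in C^1_c([0,T)\times\ov\O)$,
\begin{gather*}
\iint \Big(\r\u\cdot\varphi_t+(\r\u\otimes\u+p\bI-\bS-\bM):\na\varphi\Big)+\int_\O\r_0\u_0\cdot\varphi(0)=0,\\
\iint \Big(\H\cdot\psi_t+(\u\times\H-\nu\na\times\H)\,\na\times\psi\Big)+\int_\O\H_0\cdot\psi(0)=0 .
\end{gather*}

\item[(iv)] $E(t)\le E_0$ for a.e. $t$.

\item[(v)] For all nonnegative $\phi\in C^1_c([0,T)\times\ov\O)$,
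$$\iint\Big(\r s(\phi_t+\u\cdot\na\phi)+\sigma\phi\Big)+\int_\O(\r s)_0\phi(0)\le\iint\na K(\theta)\cdot\na\phi .$$
\end{enumerate}
A weak solution which is smooth, with positive density and temperature, is a classical solution of \eqref{mhd} and \eqref{bc}; see \cite{FN}.

\subsection{The radiative case}

\begin{Theorem}[\bf The radiative case]\label{t1}
Let $a>0$ and $0\le\alpha\le3$. For all data satisfying \eqref{data} and every $T>0$, the problem \eqref{mhd}--\eqref{eos}, \eqref{bc} has a weak solution. It satisfies $\r\theta\in L^{r_0}(Q_T)$ for some $r_0>1$. If $\H_0=0$, one can take $\H=0$.
\end{Theorem}

The choice $\alpha=0$ allows all the coefficients $\mu,\lambda,\nu,\kappa$ to be constant.

\subsection{The non-radiative case}

When $a=0$, the pressure is exactly $\r\theta$. A vacuum then has no heat capacity, and the equations contain no time derivative of its temperature. We obtain the thermal constitutive laws wherever there is gas.

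\begin{Theorem}[\bf The non-radiative case]\label{t2}
Let $a=0$ and $1<\alpha\le3$. For all data satisfying \eqref{data} and every $T>0$, there is $(\r,\u,\theta,\H)$ satisfying {\rm(i)--(iv)}, with $\r\theta\in L^{r_0}(Q_T)$ for some $r_0>1$, for which {\rm(v)} holds in the form
\begin{equation}\label{ent0}
\iint\Big(\r s(\phi_t+\u\cdot\na\phi)+1_{\{\r>0\}}\sigma\phi\Big)+\int_\O(\r s)_0\phi(0)
\le\int_{[0,T]}\int_\O\na\mathcal K_t\cdot\na\phi\,dx\,d\tau(t).
\end{equation}
Here $\tau$ is a finite measure on $[0,T]$, the map $t\mapsto\mathcal K_t$ is $\tau$-integrable with values in $W^{1,3/2}(\O)$, and
\begin{equation}\label{fourier}
\min\{\r,1\}\,\mathcal K_t\,dx\,d\tau(t)=\min\{\r,1\}\,K(\theta)\,dx\,dt .
\end{equation}
If $\H_0=0$, one can take $\H=0$.
\end{Theorem}

\begin{Remark}
The equations of mass, momentum and induction in Theorem \ref{t2} contain no defect term. Conditions \eqref{ent0}--\eqref{fourier} differ from (v) only on the vacuum, and they reduce to (v) if $\r(t,\cdot)>0$ a.e. for every $t$. In \cite{F}, too, the heat flux on the vacuum is defined by a limiting procedure.
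\end{Remark}

\begin{Remark}
The value $3/2$ of the specific heat is used only to quote the existence of approximate solutions (Proposition \ref{approx}). The rest of the proof works for any positive value. We do not treat three dimensions, nor the case $a=0$ with constant conductivity.
\end{Remark}

\bigskip

\section{The Pressure Estimate}

The estimate of this section uses neither an equation of state nor a boundary condition. We write $r'=r/(r-1)$.

\begin{Proposition}\label{press}
Let $1<r\le2$. Suppose that $\r\ge0$, $p\ge0$, $\u$ and a matrix field $\bV$ satisfy
\begin{equation}\label{abs}
\r_t+\Dv(\r\u)=0,\qquad(\r\u)_t+\Dv(\r\u\otimes\u)+\na p=\Dv\bV
\end{equation}
in $\mathcal D'(Q_T)$, and that
$$\esssup_{0<t<T}\int_\O(\r+\r|\u|^2+p)\,dx+\|\bV\|_{L^r(Q_T)}\le M .$$
Then there is $C=C(\O,T,r,M)$ such that
$$\iint_{\{\r\ge k\}}p\le Ck^{-1/(3rr')}\qquad\text{for all }k\ge1 .$$
\end{Proposition}

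\subsection{A convex test function}

For a convex function of $z=(t,x)\in\R\times\R^2$, we denote by $D^2$ its Hessian in the sense of Alexandrov, and by $D_x^2$ and $\Delta_x$ the spatial block and its trace. This Hessian exists a.e. and is the a.e. limit of the Hessians of the mollified function; see \cite[Chapter 6]{EG}.

\begin{Lemma}\label{convex}
Let $f$ be a compactly supported probability density on $\R\times\R^2$, and let $\Lambda>0$. There is a convex $1$-Lipschitz function $\Phi$ on $\R\times\R^2$ such that $\Phi-\frac\Lambda2|x|^2$ is concave in $x$, and at almost every point
\begin{equation}\label{alt}
\Delta_x\Phi\ge\Lambda\qquad\text{or}\qquad\det D^2\Phi\ge f .
\end{equation}
\end{Lemma}

\begin{proof}
By Brenier's theorem \cite{Br}, there is a convex $1$-Lipschitz function $\Phi_0$ whose gradient pushes $f\,dz$ forward to the uniform probability measure on the unit ball $B\subset\R^3$. By McCann's Jacobian equation \cite{Mc}, $\det D^2\Phi_0=|B|f$ a.e. on $\{f>0\}$. Thus $\det D^2\Phi_0\ge f$ a.e. Define
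\begin{equation}\label{env}
\Phi(t,x)=\sup\sum_i c_i\Big(\Phi_0(t,x+y_i)-\frac\Lambda2|y_i|^2\Big),
\end{equation}
where the supremum is over finite families $c_i\ge0$, $y_i\in\R^2$ with $\sum c_i=1$ and $\sum c_iy_i=0$. Then $\Phi_0\le\Phi\le\Phi_0+1/(2\Lambda)$. Each sum in \eqref{env} is convex and $1$-Lipschitz in $(t,x)$, and hence so is $\Phi$. Since $\sum c_i|x+y_i|^2=|x|^2+\sum c_i|y_i|^2$, the function $\Phi-\frac\Lambda2|x|^2$ is the concave envelope in $x$ of $\Phi_0-\frac\Lambda2|x|^2$.

Let $z=(t,x)$ be a point where $\Phi$ and $\Phi_0$ are twice differentiable and $\Delta_x\Phi(z)<\Lambda$. As $D^2_x\Phi(z)\ge0$, its eigenvalues are smaller than $\Lambda$. The concave function
$$g(y)=\Phi(t,x+y)-\frac\Lambda2|y|^2-\Phi(z)-\na_x\Phi(z)\cdot y$$
therefore vanishes to first order at $0$ and has a negative definite Hessian there. By concavity, $g(y)\le-c\min\{|y|^2,|y|\}$ on $\R^2$ for some $c>0$. So each sum in \eqref{env} is bounded above by both
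$$\Phi(z)-c\sum c_i\min\{|y_i|^2,|y_i|\}\qquad\text{and}\qquad\Phi_0(z)+\sum c_i|y_i| .$$
Along a maximizing sequence, the first bound forces $\sum c_i|y_i|\to0$. The second then gives $\Phi(z)=\Phi_0(z)$. Hence $\Phi-\Phi_0$ has a minimum at $z$, so that $D^2\Phi(z)\ge D^2\Phi_0(z)\ge0$. This proves \eqref{alt}.
\end{proof}

\subsection{Proof of Proposition \ref{press}}

It suffices to consider large $k$. Let $d(x)$ be the distance to $\partial\O$, and for small $h>0$ put
$$O_h=\{h<t<T-h,\ d(x)>h\},\qquad W=O_h\cap\{\r\ge k\},\qquad J=\iint_Wp .$$

We first estimate $J$, and may assume $J>0$. Take $\Phi$ from Lemma \ref{convex} with $f=p1_W/J$, and let $\Phi_\e$ be its mollification. Then $|\na_z\Phi_\e|\le1$, $D^2\Phi_\e\ge0$ and $D_x^2\Phi_\e\le\Lambda\bI$. The divergence theorem on a disc containing $\O$ gives $\iint\Delta_x\Phi_\e\le C$, so
$$\|D_x^2\Phi_\e\|_{L^{r'}(Q_T)}\le C\Big(\Lambda^{r'-1}\iint\Delta_x\Phi_\e\Big)^{1/r'}\le C\Lambda^{1/r}.$$
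Choose $\chi\in C_c^\infty(Q_T)$ with $0\le\chi\le1$, $\chi=1$ on $O_h$ and $|\na_z\chi|\le C/h$. Test the two equations in \eqref{abs} with $\chi\partial_t\Phi_\e$ and $\chi\na_x\Phi_\e$, and add. With ${\bf v}=(1,\u)$, this yields
$$\iint\chi\big(\r\,D^2\Phi_\e{\bf v}\cdot{\bf v}+p\,\Delta_x\Phi_\e\big)
\le\iint\chi\,\bV:D_x^2\Phi_\e+\frac Ch\le C\Big(\Lambda^{1/r}+\frac1h\Big).$$
The integrand on the left is nonnegative. By Fatou's lemma, the same bound holds with the Alexandrov Hessian of $\Phi$ on the left.

The vector ${\bf v}$ and the two spatial coordinate vectors form a basis of determinant one. Hadamard's inequality in this basis gives
$$\det D^2\Phi\le\Lambda^2\,D^2\Phi\,{\bf v}\cdot{\bf v}.$$
By \eqref{alt}, a.e. on $W$ we therefore have
$$\r\,D^2\Phi\,{\bf v}\cdot{\bf v}+p\,\Delta_x\Phi\ge p\min\Big\{\Lambda,\frac k{\Lambda^2J}\Big\}.$$
Consequently $\min\{\Lambda J,k\Lambda^{-2}\}\le C(\Lambda^{1/r}+h^{-1})$. We choose $\Lambda=k^{1/3}$ and $h=\Lambda^{-1/r}$, and obtain $\min\{J,1\}\le C\Lambda^{-1/r'}$. For large $k$ this means
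\begin{equation}\label{int}
J\le Ck^{-1/(3r')} .
\end{equation}

It remains to estimate $p$ outside $O_h$. The two time layers contribute at most $2Mh$. Let ${\bf N}$ be a smooth field on $\ov\O$ equal to $\na d$ near $\partial\O$, and put $\varphi=\min\{d,h\}{\bf N}$. Then
$$|\varphi|\le Ch,\qquad\na\varphi=1_{\{d<h\}}\na d\otimes\na d+O(h).$$
This Lipschitz field vanishes on $\partial\O$. It is a limit of smooth compactly supported fields whose gradients converge boundedly a.e., so it may be used in the momentum equation. We multiply it by time cut-offs of total variation $2$ which increase to $1$. Since $\r\u$ is bounded in $L^\infty(0,T;L^1)$, we get
$$\iint_{\{d<h\}}\big(p+\r(\u\cdot\na d)^2\big)\le Ch+C\iint_{\{d<h\}}|\bV|\le Ch^{1/r'}=Ck^{-1/(3rr')}.$$
Together with \eqref{int}, this proves Proposition \ref{press}.

\bigskip

\section{The Radiative Case}

We now prove Theorem \ref{t1}. Everything except the last paragraph of this section is valid under the hypotheses of either theorem.

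\subsection{Approximate solutions and \textit{a priori} bounds}

For $0<\dl\le1$, the \emph{$\dl$-system} is obtained from \eqref{mhd}--\eqref{eos} by the following changes:
\begin{itemize}
\item $a$ is replaced by $a+\dl$, and $\kappa$ by $\kappa+\dl\theta^3$;
\item $\dl\r^{5/3}$ is added to $p$, and $\frac32\dl\r^{5/3}$ to $\r e$;
\item $\bS$ and $\nu$ are multiplied by $1+\dl\theta$.
\end{itemize}
Its molecular pressure is $\theta^{5/2}P(\r\theta^{-3/2})$ with $P(Z)=Z+\dl Z^{5/3}$. Its viscosities and resistivity are comparable to $1+\theta$, and its conductivity to $1+\theta^3$. It therefore belongs to the known theory.

\begin{Proposition}[\cite{FN,FN2,DF}]\label{approx}
Let $\dl>0$. Let the data be smooth, with $\r_0,\theta_0>0$ on $\ov\O$, with $\u_0,\H_0$ compactly supported, and with $\Dv\H_0=0$. Then the $\dl$-system has a weak solution such that $\u$, $\H$, $\log\theta$ and $\theta^{3/2}$ belong to $L^2(0,T;H^1(\O))$. If $\H_0=0$, one can take $\H=0$.
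\end{Proposition}

For $\H=0$ this is a case of the existence theorem of Feireisl and Novotn\'y \cite[Theorem 3.1]{FN}, which is given in dimensions two and three in \cite{FN2}. The magnetic field is included in \cite{DF}. That paper is written in three dimensions, and we use its planar counterpart, which follows from the same scheme.

We truncate $\r_0$, $\u_0$ and $\log\theta_0$, smooth the results, and add a small positive constant to the density. We approximate $\H_0$ in $L^2$ by smooth compactly supported solenoidal fields. This gives data as in Proposition \ref{approx} whose densities of mass, momentum, entropy and energy converge in $L^1(\O)$ to the given ones. If $\dl_n\to0$ fast enough, this remains true for the entropy and energy of the $\dl_n$-system.

Let $(\r_n,\u_n,\theta_n,\H_n)$ be corresponding solutions. We denote by $p_n$, $s_n$, $K_n$ and $\sigma_n$ the quantities of the $\dl_n$-system, and by $\bS_n$ and $\bM_n$ the stresses of Section 1 evaluated at $\u_n$ and $\H_n$. Put
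$$a_n=a+\dl_n,\qquad \ell_n=\log\theta_n,\qquad\Sigma_n(t)=1+\int_\O\sigma_n(t)\,dx .$$
From now on, constants are independent of $n$, subsequences are not relabelled, and $\|\cdot\|_q$ is the norm of $L^q(\O)$.

We have
$$\r_ns_n\le-\tfrac32\r_n|\ell_n|-\r_n|\log\r_n|+C(1+\r_n\theta_n+a_n\theta_n^4).$$
Hence (iv), and (v) with $\phi=\phi(t)$, give
\begin{equation}\label{b1}
\begin{gathered}
\esssup_{0<t<T}\int_\O\big(\r_n|\u_n|^2+p_n+|\H_n|^2+\r_n|\log\r_n|+\r_n|\ell_n|\big)dx\le C,\\
\int_0^T\Sigma_n\,dt\le C .
\end{gathered}
\end{equation}
The mass is conserved and bounded below. By the $L\log L$ bound, the set $\{\r_n(t)\ge c\}$ thus has measure at least $c$, for some $c>0$. By Chebyshev's inequality, $|\ell_n(t)|\le C$ on half of this set. Poincar\'e's inequality and \eqref{kappa} now yield
\begin{equation}\label{b2}
\|\ell_n\|_{H^1}^2+\|\theta_n^{\alpha/2}\|_{H^1}^2+\dl_n\|\theta_n^{3/2}\|_{H^1}^2\le C\Sigma_n\qquad\text{for a.e. }t .
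\end{equation}
Since $|\na K_n|^2\le(\kappa(\theta_n)+\dl_n\theta_n^3)\sigma_n$ and $|K_n|\le C(1+|\ell_n|+\theta_n^\alpha+\dl_n\theta_n^3)$, it follows that
\begin{equation}\label{bK}
\|K_n\|_{W^{1,3/2}}\le C\Sigma_n .
\end{equation}

Put $\omega=0$ if $a>0$ and $\omega=1/\alpha$ if $a=0$. In both cases $\omega<1$ and $\|\theta_n\|_4\le C\Sigma_n^\omega$, by \eqref{b1} and \eqref{b2} respectively. Fix $r\in(1,6/5]$ with $r(1+\omega)\le2$. Because $\mu>0$ and $\mu+\lambda>0$,
\begin{equation}\label{coer}
(\theta_n^{-1}+\dl_n)\big(|\na\u_n+\na\u_n^\top|^2+|\na\times\H_n|^2\big)\le C\sigma_n .
\end{equation}
By H\"older's inequality, Korn's inequality and the div-curl estimate, the norms of $\u_n$ and $\H_n$ in $W^{1,8/5}(\O)\subset L^8(\O)$ are at most $C\Sigma_n^{(1+\omega)/2}$. Therefore
\begin{equation}\label{b3}
\|\u_n\|_{L^r(0,T;W^{1,8/5})}+\|\H_n\|_{L^r(0,T;W^{1,8/5})}+\|\theta_n\|_{L^r(Q_T)}\le C .
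\end{equation}
Moreover $\|\theta_n\|_8\le C(\Sigma_n/\dl_n)^{1/3}$ by \eqref{b2}, so \eqref{coer} gives
\begin{equation}\label{b4}
\big\|\dl_n\theta_n(|\bS_n|+|\na\times\H_n|)\big\|_{8/5}\le C\dl_n^{1/6}\Sigma_n^{5/6}.
\end{equation}
Finally, $\|\bM_n\|_{8/5}\le C\|\H_n\|_2\|\H_n\|_8$. Thus $\bV=(1+\dl_n\theta_n)\bS_n+\bM_n$ is bounded in $L^r(Q_T)$, and Proposition \ref{press} shows that
\begin{equation}\label{b5}
\iint_{\{\r_n\ge k\}}p_n\le Ck^{-1/(3rr')},\qquad k\ge1 .
\end{equation}
In particular $\dl_n\r_n^{5/3}\to0$ in $L^1(Q_T)$. For $R\ge1$ we also get
$$\iint_{\{\r_n\theta_n\ge R\}}\r_n\theta_n\le Ck^{-1/(3rr')}+R^{1-r}k^r\iint\theta_n^r .$$
With $k=R^{1/(2r')}$, the right side decays like a power of $R$. Hence
\begin{equation}\label{b6}
\|\r_n\theta_n\|_{L^{r_0}(Q_T)}\le C\qquad\text{for some }r_0\in(1,r].
\end{equation}

The next lemma is the step in which the dimension is essential.

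\begin{Lemma}\label{equi}
{\rm(a)} Let $F_n$ be bounded in $L^q(0,T;L^1(\O))$ for some $q>1$, and suppose that for some $m$,
$$|F_n|\le C\big(1+\r_n\log(2+\r_n)\big)\big(\theta_n+\theta_n^{-1}+|\u_n|\big)^m .$$
Then $F_n$ is equi-integrable on $Q_T$.

{\rm(b)} The following sequences are equi-integrable on $Q_T$:
$$\r_n|\u_n|^2,\qquad a_n\theta_n^4,\qquad\big(\r_n|\log\r_n|+\r_n|\ell_n|+a_n\theta_n^3\big)(1+|\u_n|).$$
\end{Lemma}

\begin{proof}
By \eqref{b2} and Trudinger's inequality,
\begin{equation}\label{trud}
\int_\O\exp\big(c\,\ell_n^2/\Sigma_n\big)dx\le C\qquad\text{for a.e. }t .
\end{equation}
Fix $A>1$. At times when $\Sigma_n\le A$, the functions $\theta_n$ and $\theta_n^{-1}$ are therefore bounded in every $L^j(\O)$, $j<\infty$. By \eqref{coer}, $\u_n$ is then bounded in $W^{1,j}$ for all $j<2$, and so also in every $L^j$, $j<\infty$. Writing $\r_n=(\r_n\theta_n)\theta_n^{-1}$ and using \eqref{b6}, we see that $F_n1_{\{\Sigma_n\le A\}}$ is bounded in $L^j(Q_T)$ for some $j>1$. The other times have measure at most $C/A$, and contribute at most $CA^{-1+1/q}$ to $\iint|F_n|$. This proves (a).

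In (b), the required bound in time follows from \eqref{b1} and \eqref{b3}, except for $\r_n|\u_n|(|\log\r_n|+|\ell_n|)$. This function is bounded in $L^2(0,T;L^1)$ by the Cauchy-Schwarz inequality, once we know that
$$\iint\r_n\big(\ell_n^2+\log^2\r_n\big)\le C .$$
The inequality $xy\le x\log x+e^y$ and \eqref{trud} give $\int_\O\r_n\ell_n^2\le C\Sigma_n$. Next choose $\eta>0$ with $(1-\eta)r_0>1$, and consider a point where $\r_n\ge1$. If $\theta_n\le\r_n^{-\eta}$, then $\log^2\r_n\le\eta^{-2}\ell_n^2$. Otherwise $\r_n\log^2\r_n\le C(\r_n\theta_n)^{r_0}$. The bound now follows from \eqref{b6}.
\end{proof}

\subsection{Strong convergence of $\H_n$, $\u_n$ and $\theta_n$}

By the preceding bounds and the continuity equation, we may assume that $\r_n\to\r$ in $C([0,T];L^1_{weak})$, that $\u_n\to\u$ and $\H_n\to\H$ weakly in $L^r(0,T;W^{1,8/5})$, and that $\ell_n$ converges weakly in $L^2(0,T;H^1)$. We denote the last limit by $\log\theta$. A bar denotes a weak limit in $L^1(Q_T)$.

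The induction equation bounds $\partial_t\H_n$ in $L^r(0,T;W^{-1,r})$. The Aubin-Lions lemma and \eqref{b1} give
\begin{equation}\label{H}
\H_n\to\H\quad\text{in }L^q(0,T;L^2(\O))\text{ for all }q<\infty .
\end{equation}

For the other unknowns we use a variant of \cite[Lemma 5.1]{L}.

\begin{Lemma}\label{prod}
Let $g_n\to g$ weakly in $L^1(Q_T)$ and $\partial_tg_n=\Dv F_n+\mathfrak m_n$, where $F_n$ is bounded in $L^1(Q_T)$ and the measures $\mathfrak m_n$ are uniformly bounded on compact sets. Let $f_n\to f$ weakly-$*$ in $L^\infty(Q_T)$, with $\na f_n$ bounded in $L^1(Q_T)$. Then $g_nf_n\to gf$ weakly in $L^1(Q_T)$.
\end{Lemma}

\begin{proof}
Let $\phi\in C_c^\infty(Q_T)$, and let $\zeta_\e$ be an even mollifier in $x$. For small $\e$ and all $R>0$,
$$\Big|\iint\phi g_n(f_n-f_n*\zeta_\e)\Big|\le CR\e+C\iint_{\{|g_n|>R\}}|g_n| .$$
By equi-integrability, the left side tends to zero with $\e$, uniformly in $n$. For fixed $\e$, the sequence $(\phi g_n)*\zeta_\e$ is bounded in $BV(Q_T)$, so it converges strongly in $L^1$. Hence $\iint\phi g_n(f_n*\zeta_\e)\to\iint\phi g(f*\zeta_\e)$. We conclude by letting $\e\to0$.
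\end{proof}

As in \cite{FN}, we exploit this lemma through the Young measure generated by $(\r_n,\u_n,\ell_n)$. We write $(\varrho,\xi,\ell)$ for its variables, and $\langle\cdot\rangle$, $\Cov$ and $\Var$ for its mean, covariance and variance at a point of $Q_T$. If $F$ is continuous and $F(\r_n,\u_n,\ell_n)$ is equi-integrable, then its weak limit is $\langle F\rangle$.

Apply Lemma \ref{prod} with $g_n=b(\r_n)$ and $f_n=\beta(\u_n,\ell_n)$, where $b$ and $\beta$ run through countable dense families of compactly supported $C^1$ functions. It shows that, at almost every point, \emph{$\varrho$ is independent of $(\xi,\ell)$}. In particular $\ov{\r\u}=\r\u$.

Next take $g_n=\r_nu_n^j$ with $f_n=\arctan u_n^j$, and then $g_n=\r_ns_n$ with $f_n=\arctan\ell_n$. The second choice is allowed because $\partial_t(\r_ns_n)+\Dv(\r_ns_n\u_n-\na K_n)$ is a nonnegative measure by (v), and it is uniformly bounded on compact sets by \eqref{bK} and Lemma \ref{equi}. Using Lemma \ref{equi}(b), independence, and the convergence $\dl_n\theta_n^3\to0$ in $L^1$, we obtain
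$$\r\Cov(\xi_j,\arctan\xi_j)=0,\qquad
\frac32\r\Cov(\ell,\arctan\ell)+\frac{4a}3\Cov(e^{3\ell},\arctan\ell)=0 .$$
The last term is absent if $a=0$. The covariance of two strictly increasing functions of a random variable is nonnegative, and it vanishes only if the variable is constant. Set
$$G=Q_T\ \text{ if }a>0,\qquad G=\{\r>0\}\ \text{ if }a=0 .$$
Along a subsequence, we conclude that
\begin{equation}\label{ae}
\u_n\to\u\ \text{ a.e. on }\{\r>0\},\qquad\theta_n\to\theta\ \text{ a.e. on }G .
\end{equation}

On $\{\r=0\}$ we have $\varrho=0$. Hence, for every $\w\in C(\ov{Q_T};\R^2)$ and $b\in\mathcal B$,
\begin{equation}\label{kin}
\iint\r_n|\u_n-\w|^2\to\iint\r|\u-\w|^2,\qquad\ov{\r\theta\, b(\r)}=\theta\langle\varrho\, b(\varrho)\rangle .
\end{equation}
Also $a_n\theta_n^4\to a\theta^4$ in measure, and so in $L^1(Q_T)$ by Lemma \ref{equi}.

By Egorov's theorem, $G$ is, up to a null set, an increasing union of sets $G_i$ on which $\theta_n\to\theta$ uniformly and $\theta^{\pm1}$ is bounded. Weak lower semicontinuity on each $G_i$ gives
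\begin{equation}\label{lsc}
\iint_G\sigma\phi\le\liminf_{n\to\infty}\iint\sigma_n\phi\qquad\text{for bounded }\phi\ge0 .
\end{equation}
In particular, $|\Dv\u|^2/\theta\in L^1(G)$.

\subsection{The effective viscous flux}

The tensors $\Pi_n=\r_n\theta_n\bI-\bS_n$ are bounded in $L^{r_0}(Q_T)$.

\begin{Lemma}\label{null}
Let $\varphi_n$ be continuous vector fields supported in a fixed compact subset of $Q_T$. Suppose that $\varphi_n\to0$ uniformly, that $\na\varphi_n$ is bounded in $L^q(Q_T)$ for every $q<\infty$, and that $\partial_t\varphi_n$ is bounded in $L^1(Q_T)$. Then $\iint\Pi_n:\na\varphi_n\to0$.
\end{Lemma}

\begin{proof}
Assume first that the $\varphi_n$ are uniformly Lipschitz in $(t,x)$. They are then admissible in the momentum equation, and $\na\varphi_n\to0$ weakly-$*$ in $L^\infty$. The terms $\dl_n\r_n^{5/3}$, $a_n\theta_n^4$, $\dl_n\theta_n\bS_n$ and $\bM_n$ converge strongly in $L^1$, so their contributions tend to zero. Let $D_n=\partial_t+\u_n\cdot\na$, and let $\w$ be smooth on $\ov{Q_T}$. Subtracting the continuity equation tested with $\w\cdot\varphi_n$, we find
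$$\iint\Pi_n:\na\varphi_n=-\iint\r_n(\u_n-\w)\cdot D_n\varphi_n+\iint\r_n\varphi_n\cdot D_n\w+o(1).$$
The last integral tends to zero, and $\iint\r_n|D_n\varphi_n|^2\le C$. By \eqref{kin},
$$\limsup_{n\to\infty}\Big|\iint\Pi_n:\na\varphi_n\Big|\le C\Big(\iint\r|\u-\w|^2\Big)^{1/2},$$
with $C$ independent of $\w$. Smooth fields are dense in $L^2(\r\,dx\,dt)$, so the left side is zero.

In the general case, fix $R\ge1$ and put $q=2r_0'$ and $N=R^{q-1}$. Let $\mathcal M$ be the Hardy-Littlewood maximal operator for the Euclidean distance in the variables $(Nt,x)$. Its weak $L^1$ and strong $L^q$ bounds do not depend on $N$. Thus the set
$$B_n=\big\{\mathcal M\big(|\na\varphi_n|+N^{-1}|\partial_t\varphi_n|\big)>R\big\}$$
has measure at most $CR^{-q}+C(NR)^{-1}\le CR^{-q}$. Outside $B_n$, the field $\varphi_n$ is $CR$-Lipschitz for this distance \cite{AF}.

Extend each component from the complement of $B_n$ with the same Lipschitz constant. Truncate it at $\pm\|\varphi_n\|_{L^\infty}$, and multiply by a fixed cut-off in $C_c^\infty(Q_T)$ equal to one on the supports. The resulting fields $\widetilde\varphi_n$ agree with $\varphi_n$ outside $B_n$, tend to zero uniformly, and satisfy $|\na\widetilde\varphi_n|\le CR$ and $|\partial_t\widetilde\varphi_n|\le CNR$. The first part of the proof applies to them. On the other hand,
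$$\Big|\iint\Pi_n:\na(\varphi_n-\widetilde\varphi_n)\Big|
\le C\|\Pi_n\|_{L^{r_0}}\big(R|B_n|^{2/q}+\|\na\varphi_n\|_{L^q}|B_n|^{1/q}\big)\le\frac CR .$$
Letting $n\to\infty$ and then $R\to\infty$ proves the lemma.
\end{proof}

Let $b\in\mathcal B$. Extend $c_n=b(\r_n)-\ov{b(\r)}$ by zero outside $\O$, and put $\w_n=\na\Delta^{-1}c_n$, where $\Delta^{-1}$ is the Newtonian potential on $\R^2$. By (ii) and \eqref{b3}, $c_n\to0$ in $C([0,T];L^q_{weak})$ for all $q<\infty$, so $\w_n\to0$ uniformly on $Q_T$. By the Calder\'on-Zygmund theorem and (ii), $\na\w_n$ is bounded in every $L^q(Q_T)$, $q<\infty$, and $\partial_t\w_n$ is bounded in $L^r(Q_T)$. Lemma \ref{null} with $\varphi_n=\phi\w_n$, $\phi\in C_c^\infty(Q_T)$, gives
$$\iint\phi\,\Pi_n:\na\w_n\to0 .$$
The matrix $\na\w_n$ is symmetric and has trace $c_n$. Integrating by parts, with summation over $i$ and $j$, we get
$$\iint\phi\big(\partial_ju_n^i\,\partial_iw_n^j-c_n\Dv\u_n\big)
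=\iint w_n^j\big(\partial_j\phi\Dv\u_n-\partial_i\phi\,\partial_ju_n^i\big)\to0 .$$
It follows that $\iint\phi\,c_n\big(\r_n\theta_n-(2\mu+\lambda)\Dv\u_n\big)\to0$. In view of \eqref{kin}, this says
\begin{equation}\label{evf}
\ov{b(\r)\Dv\u}-\ov{b(\r)}\Dv\u=\frac{\theta}{2\mu+\lambda}\Cov\big(\varrho,b(\varrho)\big)\qquad\text{a.e. in }Q_T .
\end{equation}

\subsection{Strong convergence of $\r_n$}

Let $V=\Var\varrho\in[0,\infty]$. It vanishes on $\{\r=0\}$, and we must show that it vanishes a.e.

Choose a smooth concave nondecreasing function $T_1$ with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. For integers $k\ge1$ put
$$T_k(z)=kT_1(z/k),\qquad Z_k(z)=T_k(z)-zT_k'(z),\qquad\ov{T_k}=\langle T_k(\varrho)\rangle .$$
Then $0\le T_k'\le1$, $0\le Z_k'\le C$ and $0\le Z_k\le T_k1_{[k,\infty)}$. Recall that $\Cov(f,g)$ is half the mean of $(f(\varrho)-f(\varrho'))(g(\varrho)-g(\varrho'))$ over two independent copies $\varrho,\varrho'$. This formula and Fatou's lemma give
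\begin{equation}\label{cov}
\Var T_k\le\Cov(\varrho,T_k),\qquad V\le\liminf_{k\to\infty}\Var T_k,\qquad0\le\Cov(\varrho,Z_k)\le CV .
\end{equation}
By dominated convergence, $\Cov(\varrho,Z_k)\to0$ wherever $V<\infty$.

\smallskip
\emph{Step 1: $\theta V$ is integrable.} By \eqref{cov}, \eqref{evf} and \eqref{coer},
\begin{align*}
\iint_{G_i}\theta\Var T_k&\le(2\mu+\lambda)\lim_{n\to\infty}\iint_{G_i}\big(T_k(\r_n)-\ov{T_k}\big)\Dv\u_n\\
&\le C\lim_{n\to\infty}\Big(\iint_{G_i}\theta_n\big|T_k(\r_n)-\ov{T_k}\big|^2\Big)^{1/2}
=C\Big(\iint_{G_i}\theta\Var T_k\Big)^{1/2}.
\end{align*}
The integral is finite, and $C$ is independent of $i$ and $k$. Letting $i,k\to\infty$, we get
\begin{equation}\label{var}
\theta V\in L^1(Q_T).
\end{equation}

\emph{Step 2: the limit satisfies {\rm(ii)}.} Pass to the limit in (ii) with $b=T_k$. By independence and \eqref{evf}, after extension by zero to $\R^2$,
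$$\partial_t\ov{T_k}+\Dv(\ov{T_k}\,\u)=h_k,\qquad h_k=\langle Z_k\rangle\Dv\u+\frac\theta{2\mu+\lambda}\Cov(\varrho,Z_k),$$
with initial value $T_k(\r_0)$. Here $\ov{T_k}$ is bounded, $\u\in L^1(0,T;W^{1,1})$ and $h_k\in L^1$. By the theory of DiPerna and Lions \cite{DL}, $\ov{T_k}\in C([0,T];L^1)$, and for $b\in\mathcal B$,
\begin{equation}\label{ren}
\partial_tb(\ov{T_k})+\Dv\big(b(\ov{T_k})\u\big)+\big(\ov{T_k}\,b'(\ov{T_k})-b(\ov{T_k})\big)\Dv\u=b'(\ov{T_k})h_k .
\end{equation}
By \eqref{b1}, $\sup_t\|\ov{T_k}-\r\|_1\le C/\log k$ for $k\ge2$. In particular $\r\in C([0,T];L^1)$.

We have $h_k\to0$ a.e. Since $\langle Z_k\rangle\le\ov{T_k}$ and $b'$ has compact support,
$$|b'(\ov{T_k})h_k|\le C_b\big(|\Dv\u|+\theta V\big).$$
By \eqref{var}, the right side of \eqref{ren} tends to zero in $L^1$. This proves (ii) for $b\in\mathcal B$. For $b(z)=z$ it follows from $\ov{\r\u}=\r\u$.

\smallskip
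\emph{Step 3: $V=0$.} As in \cite{F}, let $L_k(z)=z\int_1^zT_k(y)y^{-2}dy$. This function is convex, continuous on $[0,\infty)$ and affine for large $z$, and $zL_k'-L_k=T_k$. We may use $L_k(\cdot+\e)$ in (ii) and let $\e\to0$. This gives
$$\int_\O L_k(\r(T))\,dx-\int_\O L_k(\r_0)\,dx=-\iint T_k(\r)\Dv\u ,$$
and the same identity for $(\r_n,\u_n)$. The initial densities converge strongly in $L^1$, and $\r_n(T)\to\r(T)$ weakly. Convexity of $L_k$ therefore implies
$$\iint\ov{T_k(\r)\Dv\u}\le\iint T_k(\r)\Dv\u .$$
By \eqref{evf} and \eqref{cov},
$$\iint\theta\Var T_k\le(2\mu+\lambda)\iint\big(T_k(\r)-\ov{T_k}\big)\Dv\u .$$
The integrand on the right tends to zero a.e. Since $|T_k(\r)-\ov{T_k}|\le\sqrt V$, it is dominated by $\theta V+1_G|\Dv\u|^2/\theta$, which is integrable by \eqref{var} and \eqref{lsc}. Hence $\iint\theta V=0$ by Fatou's lemma. As $\theta>0$ a.e., we get $V=0$, that is, $\r_n\to\r$ in $L^1(Q_T)$.

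This convergence is uniform in time. Indeed, by (ii), $T_k(\r_n)$ and $T_k(\r_n)^2$ converge in $C([0,T];L^2_{weak})$, and their limits are now known to be $T_k(\r)$ and $T_k(\r)^2$. Since $T_k(\r)\in C([0,T];L^2)$, expanding the square shows that $T_k(\r_n)\to T_k(\r)$ in $C([0,T];L^2)$. With \eqref{b1} we obtain
\begin{equation}\label{rho}
\r_n\to\r\quad\text{in }C([0,T];L^1(\O)).
\end{equation}

\subsection{Passage to the limit}

We combine \eqref{ae}, \eqref{rho}, \eqref{b6} and Lemma \ref{equi}. On $\{\r=0\}$ we use that $\r_n\to0$, while $\u_n$ and $\ell_n$ are bounded in $L^1$. By Vitali's theorem,
$$\r_n\u_n\to\r\u,\qquad\r_n\u_n\otimes\u_n\to\r\u\otimes\u,\qquad p_n\to p,\qquad\r_ns_n\to\r s$$
in $L^1(Q_T)$. In view of \eqref{H}, the energy densities converge in $L^1(Q_T)$ as well. The part of $\r_ns_n\u_n$ due to the gas converges in the same way. The radiative part $\frac43a_n\theta_n^3\u_n$ is equi-integrable, and it converges weakly to $\frac43a\theta^3\u$.

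By \eqref{H} and \eqref{b3}, $\bM_n\to\bM$ strongly and $\u_n\times\H_n\to\u\times\H$ weakly in $L^1$. The artificial viscous and resistive terms vanish by \eqref{b4}. Thus the limit satisfies (i)--(iv), and $\r\theta\in L^{r_0}(Q_T)$ by \eqref{b6}. Using \eqref{lsc}, we also obtain, for every nonnegative $\phi\in C_c^1([0,T)\times\ov\O)$,
\begin{equation}\label{last}
\iint\Big(\r s(\phi_t+\u\cdot\na\phi)+1_G\,\sigma\phi\Big)+\int_\O(\r s)_0\phi(0)\le\liminf_{n\to\infty}\iint\na K_n\cdot\na\phi .
\end{equation}

Now let $a>0$. Then $G=Q_T$, and $\theta_n$ is bounded in $L^4(Q_T)$. Since $\alpha\le3$,
$$|K_n|\le C(1+|\ell_n|+\theta_n^3),\qquad|\na K_n|\le C(1+\theta_n^{3/2})\sqrt{\sigma_n}.$$
So $K_n$ and $\na K_n$ are bounded in $L^{8/7}(Q_T)$. As $K_n\to K(\theta)$ a.e., it follows that $\na K_n\to\na K(\theta)$ weakly, and \eqref{last} becomes (v). Theorem \ref{t1} is proved.

\bigskip

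\section{The Non-Radiative Case}

Let $a=0$ and $1<\alpha\le3$, so that $G=\{\r>0\}$. By Section 4, only the right side of \eqref{last} remains to be identified.

By \eqref{bK}, $K_n$ is bounded in $L^1(0,T;X)$ with $X=W^{1,3/2}(\O)$. The space $X$ is separable and reflexive. Hence a subsequence of the measures $K_n\,dt$ converges, against functions in $C([0,T];X^*)$, to an $X$-valued measure of bounded variation. By the Radon-Nikodym property, this measure has the form $\mathcal K_t\,d\tau(t)$. Inequality \eqref{last} then gives \eqref{ent0}.

To prove \eqref{fourier}, put $\beta_n=\min\{\r_n,1\}$ and $\beta=\min\{\r,1\}$. By \eqref{rho}, $\beta_n\to\beta$ in $C([0,T];L^2(\O))$, and $L^2(\O)$ embeds in $X^*$. Thus for every $\phi\in C(\ov{Q_T})$,
\begin{equation}\label{meas}
\iint\phi\,\beta_nK_n\to\int_{[0,T]}\int_\O\phi\,\beta\,\mathcal K_t\,dx\,d\tau(t).
\end{equation}

On the other hand, $\beta_nK_n\to\beta K(\theta)$ in measure. On $\{\r>0\}$ this follows from \eqref{ae}. On $\{\r=0\}$ it holds because $\beta_n\to0$ in measure and $K_n$ is bounded in $L^1$. Since $\beta_n\le\sqrt{\r_n}$, the bounds \eqref{b1} and \eqref{b2} give
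\begin{align*}
\int_\O\beta_n|K_n|\,dx
&\le C\big(1+\|\ell_n\|_1\big)+C\|\r_n\theta_n\|_1^{1/2}\big(\|\theta_n^{\alpha-1/2}\|_2+\dl_n\|\theta_n^{5/2}\|_2\big)\\
&\le C\big(\Sigma_n^{1/2}+\Sigma_n^{1-1/(2\alpha)}+\Sigma_n^{5/6}\big)\le C\Sigma_n^{5/6}.
\end{align*}
So $\beta_nK_n$ is bounded in $L^{6/5}(0,T;L^1)$, and it is equi-integrable by Lemma \ref{equi}(a). Consequently $\beta_nK_n\to\beta K(\theta)$ in $L^1(Q_T)$. Comparison with \eqref{meas} yields \eqref{fourier}, and Theorem \ref{t2} is proved.

\bigskip

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi, N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984), 125--145.

\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

\bibitem{BD} D. Bresch, B. Desjardins, \emph{On the existence of global weak solutions to the Navier-Stokes equations for viscous compressible and heat conducting fluids}, J. Math. Pures Appl. 87 (2007), 57--90.

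\bibitem{CDM} S. Conti, G. Dolzmann, S.M\"uller, \emph{The div-curl lemma for sequences whose divergence and curl are compact in $W^{-1,1}$}, C. R. Math. Acad. Sci. Paris 349 (2011), 175--178.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{DF} B. Ducomet, E. Feireisl, \emph{The equations of magnetohydrodynamics: on the interaction between matter and radiation in the evolution of gaseous stars}, Comm. Math. Phys. 266 (2006), 595--629.

\bibitem{EG} L. C. Evans, R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{F} E. Feireisl, \emph{Dynamics of Viscous Compressible Fluids}, Oxford University Press, 2004.

\bibitem{FN} E. Feireisl, A. Novotn\'y, \emph{Singular Limits in Thermodynamics of Viscous Fluids}, Birkh\"auser, 2009.

\bibitem{FN2} E. Feireisl, A. Novotn\'y, \emph{Navier-Stokes-Fourier system with general boundary conditions}, Comm. Math. Phys. 386 (2021), 975--1010.

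\bibitem{Hoff} D. Hoff, \emph{Discontinuous solutions of the Navier-Stokes equations for multidimensional flows of heat-conducting fluids}, Arch. Rational Mech. Anal. 139 (1997), 303--354.

\bibitem{HJ} D. Hoff, H. K. Jenssen, \emph{Symmetric nonbarotropic flows with large data and forces}, Arch. Ration. Mech. Anal. 173 (2004), 297--343.

\bibitem{HPZ} G. Hong, H. Peng, C. Zhu, \emph{Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier-Stokes system on tori for $\gamma>4/3$}, arXiv:2611.25843.

\bibitem{HW2} X. Hu, D. Wang, \emph{Global solutions to the three-dimensional full compressible magnetohydrodynamic flows}, Comm. Math. Phys. 283 (2008), 255--284.

\bibitem{HW1} X. Hu, D. Wang, \emph{Low Mach number limit of viscous compressible magnetohydrodynamic flows}, SIAM J. Math. Anal. 41 (2009), 1272--1294.

\bibitem{HW3} X. Hu, D. Wang, \emph{Global existence and large-time behavior of solutions to the three-dimensional equations of compressible magnetohydrodynamic flows}, Arch. Ration. Mech. Anal. 197 (2010), 203--238.

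\bibitem{HL} X. Huang, J. Li, \emph{Global classical and weak solutions to the three-dimensional full compressible Navier-Stokes system with vacuum and large oscillations}, Arch. Ration. Mech. Anal. 227 (2018), 995--1059.

\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin, \emph{Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas}, J. Appl. Math. Mech. 41 (1977), 273--282.

\bibitem{LL} J.-M. Lasry, P.-L. Lions, \emph{A remark on regularization in Hilbert spaces}, Israel J. Math. 55 (1986), 257--266.

\bibitem{LS} Q. Lei, X. Song, \emph{Global well-posedness and large-time behavior of strong solutions to the two-dimensional full compressible Navier-Stokes equations with large initial data and vacuum at infinity}, arXiv:2611.37646.

\bibitem{L} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford University Press, 1998.

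\bibitem{LZ} Y. Liu, P. Zhang, \emph{Compactness from fractional momentum bounds and weak solutions of the compressible Navier-Stokes equations}, arXiv:2611.27830.

\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.

\bibitem{PSo} P. Plotnikov, J. Soko\l owski, \emph{Compressible Navier-Stokes Equations: Theory and Shape Optimization}, Birkh\"auser, 2012.

\bibitem{PW} P. I. Plotnikov, W. Weigant, \emph{Isothermal Navier-Stokes equations and Radon transform}, SIAM J. Math. Anal. 47 (2015), 626--653.

\bibitem{PS} M. Pokorn\'y, E. Sk\v r\'\i\v sovsk\'y, \emph{Weak solutions for compressible Navier-Stokes-Fourier system in two space dimensions with adiabatic exponent almost one}, Acta Appl. Math. 172 (2021).

\bibitem{S} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

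\bibitem{Y} C. Yu, \emph{Endpoint compactness and finite-energy weak solutions for the 2D isothermal compressible Navier-Stokes}, arXiv:2610.12387.

\end{thebibliography}

\end{document}
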